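\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{remarks}[theorem]{Remarks}
\newtheorem{examples}[theorem]{Examples}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{C}\mathrm{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\id}{id}
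\newcommand{\Diff}{\operatorname{Diff}_0}
\newcommand{\Dvol}{\operatorname{Diff}_0^{\mathrm{vol}}}

\title[Flexibility of symplectic triple intersections]{Thin walls and the flexibility of symplectic triple intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
It has been known since Gromov's work of 1985 that two subsets of a symplectic manifold may be separable by a volume-preserving isotopy and yet inseparable by a Hamiltonian one. We prove that this rigidity has no analogue for three or more sets. In every dimension, any system of intersections of at least three proper closed sets that can be removed by volume-preserving isotopies can be removed by Hamiltonian isotopies.

Consequently, topology and volume are the only obstructions to covering a closed symplectic manifold by Hamiltonian images of three or more given connected open sets. This determines the minimal number of Darboux balls in an atlas, and answers a question of Rudyak and Schlenk from 2007. We also show that every closed symplectic manifold of dimension at least four is covered by three sets of arbitrarily small displacement energy, that ball packings with double overlaps are obstructed only by volume, and that a barrier for symplectic embeddings can be placed inside an arbitrarily small symplectic ball.
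\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

An intersection problem on a symplectic manifold asks to move finitely many closed sets, each by its own Hamiltonian diffeomorphism, so that prescribed subfamilies have no common point. The problem for two sets contains much of symplectic rigidity: the non-squeezing theorem~\cite{Gr85}, the persistence of Lagrangian intersections, and the Lagrangian barriers of Biran~\cite{Bi01} and of Opshtein and Schlenk~\cite{OS}. We show that this rigidity is confined to pairs. As long as no two sets are required to be disjoint, Hamiltonian isotopies achieve everything that volume-preserving isotopies do. The precise statement is in \S\ref{ss:general}. We begin with its consequences.

Throughout, $(M,\omega)$ is a connected symplectic manifold of dimension $2n$ without boundary, and all isotopies have compact support. We write
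\[
\Ham(M)\subset\Dvol(M)\subset\Diff(M)
\]
for the groups of time-one maps of Hamiltonian, volume-preserving and smooth isotopies.

\subsection{Darboux atlases and coverings}
Let $B^{2n}(a)$ be the open ball of capacity $\pi r^2=a$. A {\bf Darboux ball} in $M$ is the image of a symplectic embedding of some $B^{2n}(a)$, and the Gromov width $c_G(M)$ is the supremum of the possible~$a$. For closed $M$, let $S_B(M,\omega)$ be the least number of Darboux balls that cover $M$. It has two evident lower bounds. One is the least number $B(M)$ of smoothly embedded open balls that cover $M$. The other comes from volume:
\[
\Gamma(M,\omega):=\left\lfloor\frac{\vol M}{\vol B^{2n}(c_G(M))}\right\rfloor+1 .
\]
Rudyak and Schlenk~\cite{RS07} proved that $S_B=\max\{B,\Gamma\}$ if this maximum is at least $2n+1$, and that $S_B\le 2n+1$ otherwise. They left open the following question.

\begin{question}\label{q:RS}
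Is $S_B(M,\omega)=\max\{B(M),\Gamma(M,\omega)\}$ for every closed connected symplectic manifold?
\end{question}

The answer is known to be positive for surfaces. It is positive in general, and the balls can even be prescribed.

\begin{thm}\label{t:atlas}
Let $M$ be closed of dimension at least $4$, and let $U_1,\dots,U_m$ be Darboux balls in $M$. There exist $\phi_j\in\Ham(M)$ with $\bigcup_j\phi_j(U_j)=M$ if and only if
\[
m\ge B(M)\quad\text{and}\quad\sum_j\vol U_j>\vol M .
\]
In particular, $S_B(M,\omega)=\max\{B(M),\Gamma(M,\omega)\}$.
\end{thm}

\begin{examples}
If $M$ is simply connected, then $B(M)=n+1$, see~\cite{RS07}.

(i) The product of two spheres of areas $a\ge b$ has Gromov width $b$, so that $S_B=\lfloor 2a/b\rfloor+1$. For $a=b$, three Darboux balls suffice.

(ii) Let lines in $\CP^n$ have area $1$. Then $\CP^n$ can be covered by $n+1$ Darboux balls of capacities $a_0,\dots,a_n\le 1$ exactly when $\sum a_j^n>1$.
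\end{examples}

Balls play no special role in this statement.

\begin{thm}\label{t:cover}
Let $M$ be closed, let $m\ge3$, and let $O_1,\dots,O_m\subset M$ be non-empty connected open sets. The following are equivalent.
\begin{itemize}
\item[(i)] There exist $\phi_j\in\Ham(M)$ with $\bigcup_j\phi_j(O_j)=M$.
\item[(ii)] There exist $f_j\in\Diff(M)$ with $\bigcup_j f_j(O_j)=M$, and $\sum_j\vol O_j>\vol M$.
\end{itemize}
\end{thm}

For $m=2$, condition (i) says that $M\setminus O_1$ can be moved into $O_2$, and the equivalence fails by Gromov's theorem.

Coverings by displaceable sets underlie the rigidity of partitions of unity found in~\cite{EP06,EPZ07}. Such a covering needs at least three sets, since a displaceable set has at most half of the volume. Three are always enough.

\begin{thm}\label{t:three}
Let $M$ be closed of dimension at least $4$. For every $\eps>0$ there exists a connected open set $O\subset M$ of displacement energy less than $\eps$ such that three Hamiltonian images of $O$ cover $M$.
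\end{thm}

\subsection{Packings with overlaps}
A family of sets has {\bf multiplicity} at most $k$ if no point belongs to more than $k$ of them. Packings are the families of multiplicity one, and they are subject to many symplectic obstructions~\cite{Gr85,MP94}. None of these survives in multiplicity two.

\begin{thm}\label{t:pack}
Let $M$ have finite volume, let $2\le k<m$, and let $A_1,\dots,A_m$ be compact subsets of $M$ whose complements are non-empty and connected. The following are equivalent.
\begin{itemize}
\item[(i)] There exist $\phi_j\in\Ham(M)$ such that the sets $\phi_j(A_j)$ have multiplicity at most $k$.
\item[(ii)] There exist $f_j\in\Diff(M)$ such that the sets $f_j(A_j)$ have multiplicity at most $k$, and $\sum_j\vol A_j<k\vol M$.
\end{itemize}
\end{thm}

If the $A_j$ are symplectically embedded closed balls, the topological condition always holds, and only the volume condition remains. For instance, any two balls of capacity $a>\frac12$ in $B^4(1)$ intersect, while three closed balls of capacity $a$ can be placed there without a triple point if and only if $a<\sqrt{2/3}$.

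\subsection{Barriers in small balls}
Sackel, Song, Varolgunes and Zhu~\cite{SSVZ} asked how much must be removed from a ball before the rest embeds into a thin cylinder. In dimension four, Opshtein and Schlenk~\cite[Theorems 1 and 3]{OS} proved that finitely many Lagrangian discs suffice, also when the cylinder is replaced by any connected target of larger volume. These works measure the removed set by its dimension. If it is measured by its symplectic size, almost nothing has to be removed, whatever the dimension of the manifold.

\begin{thm}\label{t:barrier}
Let $K\subset M$ be compact with non-empty connected complement, and let $O\subset M$ be open and connected. Assume that $\vol K<\vol O$ and that $f(K)\subset O$ for some $f\in\Diff(M)$. Then for every non-empty open set $b\subset M$ there exist $\phi,\psi\in\Ham(M)$ such that
\[
\phi\bigl(K\setminus\psi(b)\bigr)\subset O .
\]
\end{thm}

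Take for $K$ a closed ball in $\R^{2n}$ and for $b$ a tiny ball. Then $O$ can be an arbitrarily thin cylinder. It can also be a thin ellipsoid that embeds into a given connected symplectic manifold $M'$ of finite volume larger than $\vol K$; such ellipsoids fill almost all of $M'$ by~\cite[Chapter~6]{Sch05}. So $K$ embeds into $M'$ after one Darboux ball of arbitrarily small capacity has been deleted. Unlike the barriers in~\cite{OS}, ours are not explicit.

\subsection{A general intersection result}\label{ss:general}
Theorems~\ref{t:atlas}--\ref{t:barrier} are deduced from one statement, in which nothing is assumed about connectedness, regularity or volume of the sets.

\begin{definition}
Let $\cI$ be a collection of subsets of $\{1,\dots,m\}$. A tuple $(A_1,\dots,A_m)$ of subsets of $M$ is {\bf $\cI$-free} if $\bigcap_{j\in I}A_j=\emptyset$ for every $I\in\cI$.
\end{definition}

\begin{thm}\label{t:main}
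Let $A_1,\dots,A_m$ be closed subsets of $M$, all different from $M$, and assume that every $I\in\cI$ has at least three elements. If there exist $f_j\in\Dvol(M)$ such that $(f_1(A_1),\dots,f_m(A_m))$ is $\cI$-free, then there exist $\phi_j\in\Ham(M)$ such that $(\phi_1(A_1),\dots,\phi_m(A_m))$ is $\cI$-free.
\end{thm}

\begin{remarks}
(i) Both hypotheses are needed. The statement fails for pairs, and a triple containing $M$ is a pair.

(ii) The proof allows $\cI$ to contain pairs, provided that $f_j$ is already Hamiltonian for each index $j$ that occurs in a pair.

(iii) The proof gives no bound on the derivatives or on the Hofer norms of the~$\phi_j$.
\end{remarks}

The argument has two parts. A wall is the product of a circle in a symplectic plane with a small ball in the complementary directions. We first show that any number of parallel walls can be put in general position: the sets $A_2,\dots,A_m$ can be moved so that no two of them meet on a wall. The walls can then be added to $A_1$ without creating a forbidden intersection. In the second part we use such walls to cut a piece out of a domain and to glue it back in a different position. To first order, these operations and Hamiltonian flows approximate every deformation of the boundary with zero flux. A continuity argument finishes the proof.

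\subsection{Related results and references}

\medskip\noindent
{\bf Flexibility up to small sets.}
Katok~\cite{Ka73} showed that Hamiltonian diffeomorphisms can imitate volume-preserving ones outside a set of small measure. The embeddings of~\cite{SSVZ,OS}, and those of Haim-Kislev, Hind and Ostrover~\cite{HHO}, who remove parallel symplectic hyperplanes, replace small measure by small dimension for particular domains. The paper~\cite{OS} was the starting point of this work. In a covering problem no exceptional set is allowed, and the task is to have the other sets absorb it.

\medskip\noindent
{\bf Atlases and packings.}
The proof in~\cite{RS07}, which follows an idea of Gromov, covers $M$ by $2n+1$ families of disjoint small cubes and transports each family into a ball. Dimension theory forces the number $2n+1$ in this approach. We start instead from an arbitrary smooth covering and change its members one at a time. For disjoint balls in a ball of dimension at least six, Siegel and Yao~\cite{SY} conjectured that volume and the two-ball theorem are the only obstructions; see the preprint~\cite{OAI} for a proof. That problem concerns pairwise disjointness, and we do not use it.

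\medskip\noindent
{\bf Ingredients.}
The Hamiltonians $\beta(z)G(w)$ in Lemma~\ref{l:cut} are the lifts used in symplectic folding~\cite{LM95,Sch05}. That sets which are thin in one symplectic plane take up little room is familiar from Guth's work~\cite{Gu08}. The duality between invariant measures and coboundaries in Proposition~\ref{p:first} goes back to Sullivan~\cite{Su76}, and was applied to Hamiltonian displacement by Laudenbach and Sikorav~\cite{LS94}. Otherwise we need only standard facts: normal forms, Moser's theorem~\cite{Mo65}, Banyaga's fragmentation lemma~\cite{Ba78}, and the transitivity of $\Ham$ on tuples of distinct points~\cite{Bo69}.

\medskip\noindent
{\bf Organisation of the paper.}
Section~\ref{s:walls} puts walls in general position. Section~\ref{s:flex} shows that a Hamiltonian invariant property of compact sets that is stable under adding walls is invariant under volume-preserving isotopies. Theorems~\ref{t:main} and~\ref{t:pack} are proved in Section~\ref{s:inter}, and the remaining theorems in Section~\ref{s:appl}.

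\medskip\noindent
{\bf Notation and conventions.}
\begin{itemize}
\item Volumes are computed with $\Omega:=\omega^n/n!$.
\item For $U\subset M$ open, $\Ham(U)$ consists of the time-one maps of Hamiltonians with compact support in $U$. We extend them to $M$ by the identity, and do the same for $\Dvol(U)$ and $\Diff(U)$.
\item A {\bf box} is an open subset of $M$ identified symplectically with a product $R\times W$, where $R\subset\R^2$ is an open rectangle and $W\subset\R^{2n-2}$ is an open round ball. If $n=1$, then $W$ is a point. Points of a box are written $(z,w)$ with $z=(x,y)$, and diameters in a box are Euclidean.
\item Arcs and circles are compact and smoothly embedded.
\end{itemize}

\section{Walls in general position}\label{s:walls}

\begin{definition}
A {\bf system of walls} of width less than $r$ in a box $R\times W$ is a finite union
\[
\Sigma=\bigcup_l C_l\times B_l ,
\]
where the $C_l\subset R$ are pairwise disjoint circles and the $B_l\subset W$ are closed round balls of diameter less than $r$.
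\end{definition}

The aim of this section is Proposition~\ref{p:walls}. It is essential there that the admissible width does not depend on the number of walls.

\subsection{Clearing small pieces of walls}

\begin{lemma}\label{l:swell}
If $(A_1,\dots,A_m)$ is an $\cI$-free tuple of closed sets, there exist open sets $V_j\supset A_j$ such that $(\overline V_1,\dots,\overline V_m)$ is $\cI$-free.
\end{lemma}

\begin{proof}
The union of the sets $\bigcap_{j\in I\setminus\{1\}}A_j$ over all $I\in\cI$ containing $1$ is closed and disjoint from $A_1$. Choose $V_1\supset A_1$ with closure disjoint from it, replace $A_1$ by $\overline V_1$, and continue with the next index.
\end{proof}

\begin{lemma}\label{l:points}
Let $A\ne M$ be closed and $V\supset A$ open. For every finite set $S\subset M$ there exists $\psi\in\Ham(V)$ with $\psi(A)\cap S=\emptyset$.
\end{lemma}

\begin{proof}
No component of $V$ lies in $A$. Indeed, its closure would then lie in $V$, so it would be both open and closed in $M$. Each component of $V$ therefore contains a non-empty open set disjoint from $A$. Move the points of $S\cap V$ into these open sets by an element of $\Ham(V)$, and let $\psi$ be its inverse.
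\end{proof}

\begin{lemma}\label{l:clear}
Let $A\ne M$ be closed and $V\supset A$ open, and let $Q$ be a compact subset of a box $P=R\times W$. Then there exists $r>0$ with the following property. Let $\gamma_1,\dots,\gamma_p\subset R$ be any number of pairwise disjoint arcs and $B_1,\dots,B_p\subset W$ closed round balls, such that each $E_i:=\gamma_i\times B_i$ lies in $Q$ and has diameter less than $r$. Then there exists $\psi\in\Ham(M)$ with
\[
\psi(A)\subset V\setminus\bigcup_i E_i .
\]
\end{lemma}

\begin{proof}
{\bf Step 1: The choice of $r$.}
Take open sets with
\[
A\subset V_1\subset\overline V_1\subset V_2\subset\overline V_2\subset V .
\]
Cover the compact set $Q\cap\overline V_1$ by finitely many smaller boxes $P_\alpha=R_\alpha\times W_\alpha\subset P\cap V_2$, in the coordinates of $P$, and pick a point in each. By Lemma~\ref{l:points} there exists $\psi_0\in\Ham(V_1)$ such that the closed set $A':=\psi_0(A)\subset V_1$ misses these points. Hence there are boxes
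\[
R'_\alpha\times W'_\alpha\subset P_\alpha\setminus A' .
\]
By compactness of $Q$ we can choose $r>0$ such that
\begin{itemize}
\item[(a)] every subset of $Q$ of diameter less than $r$ that meets $\overline V_1$ lies in some $P_\alpha$;
\item[(b)] if $n\ge2$, then $r$ is smaller than the radius of each $W'_\alpha$;
\item[(c)] every subset of $P$ of diameter less than $2r$ that meets both $Q$ and $\overline V_2$ lies in~$V$.
\end{itemize}

\smallskip\noindent
{\bf Step 2: Clearing discs of codimension two.}
Now let the $E_i$ be given. Pick $z_i\in\gamma_i$ and set $F_i:=\{z_i\}\times B_i$. These discs have distinct $z$-coordinates. We move those that meet $\overline V_1$, one after the other, keeping the $z$-coordinates distinct.

Such a disc $F_i$ lies in some $P_\alpha$ by (a). Choose a path in $R_\alpha$ from $z_i$ to a point of $R'_\alpha$ that avoids the finitely many current $z$-coordinates of the other discs. By (b) and the convexity of $W_\alpha$, we can at the same time translate $B_i$ within $W_\alpha$ until it lies in $W'_\alpha$. This is a path of translations, and so it is generated by affine Hamiltonians. The trace of $F_i$ is a compact subset of $P_\alpha$ that misses all the other discs. Cutting off the Hamiltonians near this trace gives an element of $\Ham(V_2)$ that takes $F_i$ into $R'_\alpha\times W'_\alpha$ and fixes the other discs.

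Let $\psi_1\in\Ham(V_2)$ be the composition of these maps. The discs that have not been moved are disjoint from $V_1\supset A'$. Thus $\psi_1(F_i)\cap A'=\emptyset$ for all $i$. The closed set $A'':=\psi_1^{-1}(A')$ lies in $V_2$ and misses every $F_i$. It therefore misses $U_i\times B_i$ for some neighbourhood $U_i$ of $z_i$.

\smallskip\noindent
{\bf Step 3: Contracting the arcs.}
Choose pairwise disjoint open sets $N_i\subset P$ of diameter less than $2r$ with $E_i\subset N_i$. Near $\gamma_i$ there are area-preserving coordinates $(s,t)$ in which $z_i=(0,0)$ and $\gamma_i\subset\{t=0\}$. The time-one map of a suitable multiple of the function $st$ contracts $\gamma_i$ along itself into $U_i$. Multiply this function by a cut-off in $z$ that equals $1$ near $\gamma_i$ and by a cut-off in $w$ that equals $1$ near $B_i$, so that the product is supported in $N_i$. The sum of these Hamiltonians generates $\psi_2\in\Ham(\bigcup N_i)$ with $\psi_2(E_i)\subset U_i\times B_i$.

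The set $\psi_2^{-1}(A'')$ misses every $E_i$. It lies in $V$, since by (c) each $N_i$ that meets $A''$ is contained in $V$. So $\psi:=\psi_2^{-1}\psi_1^{-1}\psi_0$ is as required.
\end{proof}

\subsection{Adding walls to one of the sets}

\begin{proposition}\label{p:walls}
Assume that every $I\in\cI$ containing $1$ has at least three elements. Let $(A_1,\dots,A_m)$ be an $\cI$-free tuple of closed sets with $A_j\ne M$ for $j\ge2$, and let $Q$ be a compact subset of a box. Then there exists $r>0$ such that for every system of walls $\Sigma\subset Q$ of width less than $r$ there are $\psi_2,\dots,\psi_m\in\Ham(M)$ for which
\[
\bigl(A_1\cup\Sigma,\ \psi_2(A_2),\dots,\psi_m(A_m)\bigr)
\]
is $\cI$-free.
\end{proposition}

\begin{proof}
Let $V_j$ be given by Lemma~\ref{l:swell}. Choose $r$ such that Lemma~\ref{l:clear} holds with the constant $2r$ for each of the pairs $(A_j,V_j)$, $j\ge2$. Let $\Sigma=\bigcup C_l\times B_l$ have width less than $r$.

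Choose pairwise disjoint subsets $G_2,\dots,G_m$ of $\bigcup C_l$, each a finite union of short open intervals, such that every $\bigl(\bigcup C_l\bigr)\setminus G_j$ is a disjoint union of arcs of diameter less than $r$. Apply Lemma~\ref{l:clear} to these arcs, pairing an arc in $C_l$ with the ball $B_l$. We obtain $\psi_j$ such that
\[
\psi_j(A_j)\subset V_j\quad\text{and}\quad\psi_j(A_j)\cap\Sigma\subset G_j\times W .
\]
By the first inclusion, $(A_1,\psi_2(A_2),\dots,\psi_m(A_m))$ is $\cI$-free. By the second, a point of $\Sigma$ belongs to at most one of the sets $\psi_j(A_j)$. Every $I\in\cI$ containing $1$ contains two further indices, so adding $\Sigma$ to $A_1$ creates no forbidden intersection.
\end{proof}

\begin{remark}\label{r:curves}
Near each of its points, a smoothly embedded curve is contained in the axis $\{y=0,\ w=0\}$ of a suitable box, and a short segment of this axis lies in $C\times\{0\}$ for some circle $C\subset R$. Thus every arc or circle in $M$ is a finite union of pieces, each of which lies in walls of arbitrarily small width within a fixed compact subset of a box. Applying Proposition~\ref{p:walls} finitely many times, we can therefore add any finite union of arcs and circles to $A_1$, at the cost of moving the other sets by elements of $\Ham(M)$.
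\end{remark}

\section{Flexible families of compact sets}\label{s:flex}

In this section $M_0$ is an open subset of $M$.

\begin{definition}\label{d:flex}
A family $\cG$ of compact subsets of $M$ is {\bf flexible on $M_0$} if it has the following properties.
\begin{itemize}
\item[(F1)] Every $K\in\cG$ has a neighbourhood all of whose compact subsets belong to~$\cG$.
\item[(F2)] $\cG$ is invariant under $\Ham(M_0)$.
\item[(F3)] For every $K\in\cG$ and every compact subset $Q$ of a box in $M_0$ there exists $r>0$ such that $K\cup\Sigma\in\cG$ for all systems of walls $\Sigma\subset Q$ of width less than $r$.
\end{itemize}
\end{definition}

\begin{theorem}\label{t:flex}
A family that is flexible on $M_0$ is invariant under $\Dvol(M_0)$.
\end{theorem}

Fix such a family $\cG$. For compact sets $K,K'$ we write
\[
K\preceq K'\quad\text{if}\quad K'\in\cG\ \Longrightarrow\ K\in\cG .
\]
This relation is transitive. By (F1) and (F2) it holds whenever an element of $\Ham(M_0)$ takes $K$ into $K'$.

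\subsection{Cutting and pasting}

\begin{lemma}\label{l:cut}
Let $R\times W\subset M_0$ be a box, $D\subset R$ a smoothly embedded closed disc, and $g\in\Ham(W)$. Let $K,K'$ be compact sets such that
\begin{itemize}
\item $K$ and $K'$ agree outside $D\times W$;
\item $K\cap\bigl((R\setminus D)\times W\bigr)=Z\times W$ for some set $Z\subset R\setminus D$;
\item $K'\cap(D\times W)=(\id\times g)\bigl(K\cap(D\times W)\bigr)$.
\end{itemize}
Then $K\preceq K'$.
\end{lemma}

\begin{proof}
There is nothing to prove if $n=1$. Let $n\ge2$ and $K'\in\cG$. Choose a closed disc $D^+\subset R$ with $D$ in its interior, and a closed ball $W^+\subset W$ whose interior contains the support of a Hamiltonian generating $g$. Let $r$ be given by (F3) for $K'$ and $Q=D^+\times W^+$. By the fragmentation lemma,
\[
g=g_L\circ\dots\circ g_1 ,
\]
where $g_l$ is generated by a Hamiltonian $G_l(t,w)$ supported in the interior of a closed round ball $B_l\subset W^+$ of diameter less than $r$.

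Choose nested closed discs $D^+\supset D_1\supset\dots\supset D_L\supset D$ whose boundary circles $C_l$ are disjoint from each other and from $D$. By (F3) and (F1) there are pairwise disjoint closed annular neighbourhoods $N_l\subset R\setminus D$ of the $C_l$ such that
\[
K'':=K'\cup\bigcup_l N_l\times B_l\ \in\ \cG .
\]
Let $\beta_l$ be a smooth function on $R$ that equals $1$ near the closure of $D_l\setminus N_l$ and is supported in the interior of $D_l\cup N_l$. Let $\Phi_l$ be the time-one map of $\beta_l(z)G_l(t,w)$. It equals $\id\times g_l$ on $(D_l\setminus N_l)\times W$, it maps $N_l\times B_l$ to itself, and it is the identity everywhere else.

We claim that $\Phi:=\Phi_L\circ\dots\circ\Phi_1$ takes $K$ into $K''$. Points outside the box are fixed. Let $(z,w)\in K$ lie in the box. If $z\in D$, then $\Phi(z,w)=(z,g(w))\in K'$. If $z\notin D$ and none of the maps $\Phi_l$ changes the first coordinate, then $\Phi(z,w)\in Z\times W\subset K'$. Otherwise the point lies in $N_l\times B_l$ after the application of some $\Phi_l$. The later maps are supported over discs disjoint from $N_l$, so it stays there. This proves the claim, and $K\in\cG$ follows.
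\end{proof}

\subsection{Deformations to first order}
Let $\cU$ be the space of smooth functions on $M$ that are constant outside a compact set. Let $\rho\in\cU$ have $0$ as a regular value and be positive outside a compact set. Put
\[
K:=\{\rho\le0\},\qquad Y:=\{\rho=0\},\qquad Y_0:=Y\cap M_0 ,
\]
and $K[u]:=\{\rho\le u\}$ for small $u\in\cU$. All of these sets except $Y_0$ are compact. The hypersurface $Y$ carries the characteristic vector field $X:=X_\rho|_Y$ and the volume form $\mu:=\iota_\nu\Omega|_Y$, where $\nu$ is any vector field along $Y$ with $d\rho(\nu)=1$.

Outside any neighbourhood of $Y$, the function $|\rho|$ is bounded away from zero. Hence for $u',u\in\cU$,
\begin{equation}\label{e:compare}
u'<u\text{ on }Y\quad\Longrightarrow\quad K[\tau u']\subset K[\tau u]\text{ for all small }\tau>0 .
\end{equation}

\begin{proposition}\label{p:first}
Let $v\in C_c^\infty(Y_0)$ satisfy $\int_{Y'}v\,\mu=0$ for every component $Y'$ of $Y_0$, and let $u\in\cU$ satisfy $u>v$ on $Y$. Then $K\preceq K[\tau u]$ for all sufficiently small $\tau>0$.
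\end{proposition}

\begin{proof}
Let $\cC$ be the set of all $v\in C^\infty(Y)$ for which the conclusion holds: for every $u\in\cU$ with $u>v$ on $Y$, we have $K\preceq K[\tau u]$ for all small $\tau>0$. Then $0\in\cC$ by~\eqref{e:compare}. Since $Y$ is compact and the inequality $u>v$ is strict, $\cC$ is closed in $C^\infty(Y)$ for the uniform norm.

\smallskip\noindent
{\bf Step 1: If $v\in\cC$ and $h\in C_c^\infty(Y_0)$, then $v+Xh\in\cC$.}
Choose $H\in C_c^\infty(M_0)$ with $H|_Y=-h$. Then $d\rho(X_H)=-dH(X_\rho)=Xh$ on $Y$. Let $u>v+Xh$ on $Y$. For small $\eta>0$, the function
\[
u':=u-d\rho(X_H)-\eta
\]
exceeds $v$ on $Y$, so that $K\preceq K[\tau u']$ for small $\tau$. For $p\in K[\tau u']$ we have, with errors uniform in $p$,
\[
\rho(\phi_H^\tau(p))=\rho(p)+\tau\,d\rho(X_H)(p)+O(\tau^2)
\le\tau u(\phi_H^\tau(p))-\tau\eta+O(\tau^2) .
\]
Thus $\phi_H^\tau(K[\tau u'])\subset K[\tau u]$ for small $\tau$, and so $K\preceq K[\tau u]$.

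\smallskip
By Darboux's theorem with one prescribed coordinate, every point of $Y_0$ lies in a box $I\times J\times W\subset M_0$ on which $\rho=y$. Here $I$ and $J\ni0$ are open intervals. We call this a {\it flow box}. In it, $Y=I\times\{0\}\times W$, the field $X$ is $\pm\partial_x$, and $\mu$ is, up to sign, the Lebesgue form $dx\,dw$. For $b\in C_c^\infty(I)$, $a\in C_c^\infty(W)$ and $g\in\Ham(W)$, consider the function on $Y$ given by
\begin{equation}\label{e:ell}
\ell(x,w):=b(x)\bigl(a(g^{-1}(w))-a(w)\bigr)
\end{equation}
in the flow box and by zero elsewhere.

\smallskip\noindent
{\bf Step 2: If $v\in\cC$, then $v+\ell\in\cC$.}
Choose an open interval $I'\Subset I$ containing $\supp b$, an open interval $J'\Subset J$ containing $0$, and an open ball $W'\Subset W$ with $\supp a\subset W'$ and $g\in\Ham(W')$. Integrating in $x$ and cutting off, we find $h\in C_c^\infty(I\times W)$ such that
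\[
v_1:=v+Xh\quad\text{equals}\quad b(x)a(w)\quad\text{on }I'\times W' .
\]
By Step 1, $v_1\in\cC$. Again by Step 1, it suffices to prove that $v_2:=v_1+\ell$ belongs to $\cC$.

Let $u>v_2$ on $Y$, and choose $\eta>0$ with $u>v_2+\eta$ on $Y$. Extend $v_2+\eta$ to a function $u_2\in\cU$ that does not depend on $y$ in $I'\times J'\times W'$. Put $u_1:=u_2-\zeta(y)\ell(x,w)$, where $\zeta\in C_c^\infty(J)$ equals $1$ on $J'$. Then $u_1=v_1+\eta$ on $Y$. In the box $R\times W'$, where $R:=I'\times J'$, we have
\begin{align*}
K[\tau u_1]&=\bigl\{y\le\tau\eta+\tau\,b(x)a(w)\bigr\},\\
K[\tau u_2]&=\bigl\{y\le\tau\eta+\tau\,b(x)a(g^{-1}(w))\bigr\}.
\end{align*}
Fix a closed disc $D\subset R$ that contains $\supp b\times[-\delta,\delta]$ for some $\delta>0$. For small $\tau$, a point of the flow box with $|y|>\delta$ belongs to $K[\tau u_i]$ exactly when $y<0$. Hence the two sets agree outside $D\times W'$, and over $R\setminus D$ both are given by $y\le\tau\eta$. Over $D$, the second is the image of the first under $\id\times g$. Using in turn $v_1\in\cC$, Lemma~\ref{l:cut} and~\eqref{e:compare}, we obtain
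\[
K\preceq K[\tau u_1]\preceq K[\tau u_2]\subset K[\tau u]
\]
for all small $\tau>0$. Thus $v_2\in\cC$.

\smallskip\noindent
{\bf Step 3: Duality.}
Let $\cL\subset C^\infty(Y)$ be the linear span of the functions $Xh$ with $h\in C_c^\infty(Y_0)$ and of the functions~\eqref{e:ell}, for all flow boxes. Both kinds of generators are stable under multiplication by scalars. So $\cL\subset\cC$ by Steps 1 and 2, and it remains to show that the function $v$ of the proposition is a uniform limit of elements of $\cL$. By the Hahn--Banach theorem, this means that $\sigma(v)=0$ for every finite signed measure $\sigma$ on $Y$ that vanishes on $\cL$.

In a flow box such a measure satisfies $\partial_x\sigma=0$. Hence $\sigma=dx\otimes\sigma'$ there, for a distribution $\sigma'$ on $W$. Testing against~\eqref{e:ell} gives $\sigma'(a\circ g^{-1})=\sigma'(a)$ for all $a\in C_c^\infty(W)$ and $g\in\Ham(W)$. Let $g$ run through a Hamiltonian flow that for short times is a translation near $\supp a$. Differentiating, we see that all partial derivatives of $\sigma'$ vanish. So $\sigma$ is a constant multiple of $\mu$ in each flow box, and hence on each component of $Y_0$. The support of $v$ meets finitely many components, and $v\mu$ has integral zero on each of them. Therefore $\sigma(v)=0$.
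\end{proof}

\subsection{Proof of Theorem~\ref{t:flex}}
Let $f_t$, $t\in[0,1]$, be a volume-preserving isotopy with $f_0=\id$ and compact support in $M_0$, generated by vector fields $\xi_t$. Let $A$ be compact with $f_1(A)\in\cG$. Since $\Dvol(M_0)$ is a group, it suffices to show that $A\in\cG$.

\smallskip\noindent
{\bf The exact case.}
Assume first that each of the closed forms $\iota_{\xi_t}\Omega$ has a primitive with compact support in $M_0$. By (F1) and Sard's theorem we can choose $\rho_0\in\cU$ and $\eps>0$ such that $\rho_0<0$ on $A$, $\rho_0>\eps$ outside a compact set, the interval $[0,\eps]$ consists of regular values, and $f_1(\{\rho_0\le\eps\})\in\cG$. Put
\[
\rho_t:=\rho_0\circ f_t^{-1}-\eps t,\qquad K_t:=\{\rho_t\le0\},\qquad T:=\{t\in[0,1]\mid K_t\in\cG\}.
\]
Then $1\in T$, and $T$ is open in $[0,1]$ by (F1).

Fix $t<1$. We apply Proposition~\ref{p:first} with $\rho=\rho_t$ and $v=d\rho_t(\xi_t)|_Y$. The form $v\mu$ is the restriction of $\iota_{\xi_t}\Omega$ to $Y$. By Stokes' theorem, its integral over each component of $Y_0$ vanishes. Take $u:=d\rho_t(\xi_t)+\eps/2$. Since
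\[
\rho_{t+\tau}=\rho_t-\tau\bigl(d\rho_t(\xi_t)+\eps\bigr)+O(\tau^2)
\]
uniformly on $M$, we have $\{\rho_t\le\tau u\}\subset K_{t+\tau}$ for small $\tau>0$. Therefore
\begin{equation}\label{e:step}
K_t\preceq K_{t+\tau}\quad\text{for all sufficiently small }\tau>0 .
\end{equation}

Let $t_0:=\inf T$. If $t_0$ were not in $T$, there would be arbitrarily small $\tau>0$ with $t_0+\tau\in T$, and~\eqref{e:step} would give $t_0\in T$. So $t_0\in T$, and since $T$ is open, $t_0=0$. Thus $A\subset K_0\in\cG$.

\smallskip\noindent
{\bf The general case.}
Let $M_1$ be the interior of a compact smooth domain in $M_0$, chosen so that it contains the support of the isotopy. Choose oriented circles $c_1,\dots,c_p\subset M_1$ whose classes form a basis of $H_1(M_1;\R)$. By (F1), (F3) and the decomposition of curves in Remark~\ref{r:curves}, the set $f_1(A)\cup\bigcup c_i$ belongs to $\cG$. By (F1) there are compact neighbourhoods $N_i\subset M_1$ of the $c_i$ with
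\[
f_1(A)\cup\bigcup_i N_i\ \in\ \cG .
\]
The Poincar\'e dual of $c_i$ in $H^{2n-1}_c(M_1;\R)$ is represented by a closed form $\iota_{\zeta_i}\Omega$, where $\zeta_i$ is a vector field supported in $N_i$. Write
\[
[\iota_{\xi_t}\Omega]=\sum_i a_i(t)\,[\iota_{\zeta_i}\Omega] ,
\]
and let $h_t$ be the volume-preserving isotopy generated by $-\sum_i a_i(t)\zeta_i$. The isotopy $h_t\circ f_t$ is generated by $(h_t)_*\xi_t-\sum_i a_i(t)\zeta_i$. Since $h_t$ acts trivially on $H^{2n-1}_c(M_1;\R)$, this isotopy is exact in the sense above. Moreover $h_1(f_1(A))\subset f_1(A)\cup\bigcup N_i$, so $h_1(f_1(A))\in\cG$. By the exact case, $A\in\cG$. \qed

\section{Multiple intersections}\label{s:inter}

\subsection{Proof of Theorem~\ref{t:main}}
We make the maps $f_j$ Hamiltonian one at a time. It suffices to prove the following claim, and to apply it successively to each index in place of $1$.

\begin{quote}
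{\it If $A_1,A'_2,\dots,A'_m$ are proper closed subsets of $M$, $f\in\Dvol(M)$, and $(f(A_1),A'_2,\dots,A'_m)$ is $\cI$-free, then there are $\psi_j\in\Ham(M)$ such that $(A_1,\psi_2(A'_2),\dots,\psi_m(A'_m))$ is $\cI$-free.}
\end{quote}
Indeed, composing with $\psi_j$ keeps a map in $\Dvol(M)$, and keeps it Hamiltonian if it already is.

Choose a relatively compact open set $M_0$ with $f\in\Dvol(M_0)$, and put
\[
A:=A_1\cap\overline{M_0},\qquad F:=A_1\setminus M_0 .
\]
Let $\cG$ be the family of compact sets $K$ for which there exist $\psi_j\in\Ham(M)$ such that
\[
\bigl(K\cup F,\ \psi_2(A'_2),\dots,\psi_m(A'_m)\bigr)
\]
is $\cI$-free. This family is flexible on $M_0$. Property (F1) follows from Lemma~\ref{l:swell}. For (F2), apply an element of $\Ham(M_0)$ to the whole tuple, and note that it fixes $F$. Property (F3) is Proposition~\ref{p:walls}.

Since $f(A)\cup F=f(A_1)$, we have $f(A)\in\cG$. Theorem~\ref{t:flex} gives $A\in\cG$. As $A\cup F=A_1$, this is the claim. \qed

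\subsection{From smooth to volume-preserving isotopies}
We use Moser's theorem~\cite{Mo65} in the following form. Let $\Omega_0,\Omega_1$ be positive volume forms on a connected oriented manifold $U$ whose difference has compact support and integral zero. Then $h^*\Omega_1=\Omega_0$ for some $h\in\Diff(U)$. By the parametric version of this statement, a volume-preserving element of $\Diff(M)$ belongs to $\Dvol(M)$.

\begin{lemma}\label{l:moser}
Let $A\subset M$ be compact with non-empty connected complement, and let $U\subset M$ be open and connected with $\vol A<\vol U$. If $f(A)\subset U$ for some $f\in\Diff(M)$, then $f'(A)\subset U$ for some $f'\in\Dvol(M)$.
\end{lemma}

\begin{proof}
Put $U':=f^{-1}(U)\supset A$ and $\Omega':=f^*\Omega$. Since $\int_A\Omega<\int_{U'}\Omega'$, there is a volume form $\Omega''$ that equals $\Omega$ near $A$ and such that $\Omega''-\Omega'$ has compact support in $U'$ and integral zero. Then $\Omega''-\Omega$ has compact support in $M\setminus A$ and integral zero. Moser's theorem on the connected manifolds $U'$ and $M\setminus A$ gives $h_1\in\Diff(U')$ and $h_2\in\Diff(M\setminus A)$ with
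\[
h_1^*\Omega'=\Omega'',\qquad h_2^*\Omega''=\Omega .
\]
The map $f':=f\circ h_1\circ h_2$ preserves $\Omega$, and $f'(A)=f(h_1(A))\subset U$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:pack}}
Assume (i), and let $N$ be the sum of the characteristic functions of the sets $\phi_j(A_j)$. Then $N\le k$, so $\sum\vol A_j\le k\vol M$. In the case of equality, the open set $\{N<k\}$ would have measure zero, and so $N\equiv k$. Upper semicontinuous functions with constant sum are continuous. Hence each $A_j$ would be open and closed, and therefore empty, contradicting $N\equiv k$. This proves (ii).

Now assume (ii). Let $\cI$ be the collection of all subsets of $\{1,\dots,m\}$ with $k+1\ge3$ elements. A tuple is then $\cI$-free exactly when its multiplicity is at most $k$. For each $k$-element subset $S\subset\{1,\dots,m\}$ choose a point $p_S\in M$, all these points being distinct.

\smallskip\noindent
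{\bf Step 1: Connected thickenings.}
We construct an $\cI$-free tuple of connected open sets $U_j$ such that $U_j$ contains an image of $A_j$ under $\Diff(M)$, and contains $p_S$ whenever $j\in S$.

By Lemmas~\ref{l:swell} and~\ref{l:points} we may assume that no $f_j(A_j)$ contains any $p_S$. Enlarge these sets to an $\cI$-free tuple of compact smooth domains that still miss the $p_S$. Choose disjoint small closed balls around the $p_S$, away from these domains, and add the ball around $p_S$ to the $j$-th domain for each $j\in S$. The resulting compact sets $K_j$ form an $\cI$-free tuple, and each has finitely many components. Since $k<m$, each $K_j$ misses a neighbourhood of some $p_S$.

We now work in the connected manifold $M':=M\setminus\bigcup_S\{p_S\}$. Choose finitely many arcs in $M'$ whose union with $K_1$ is connected. By Remark~\ref{r:curves}, applied to the proper closed subsets $K_j\cap M'$ of $M'$, we can add these arcs to $K_1$ after moving the other sets by elements of $\Ham(M')$. Repeat this for $j=2,\dots,m$. The moves preserve connectedness and are the identity near the $p_S$. So in the end all $K_j$ are connected, the tuple is $\cI$-free in $M$, and $p_S\in K_j$ for $j\in S$. Lemma~\ref{l:swell} provides the $U_j$.

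\smallskip\noindent
{\bf Step 2: Distributing the volume.}
Let $V:=\vol M$ and $v_j:=\vol A_j/V$. Then $v_j<1$ and $\sum v_j<k<m$, so there are $s_j\in(v_j,1)$ with $\sum s_j=k$. The vertices of the polytope $\{s\in[0,1]^m\mid\sum s_j=k\}$ are the characteristic vectors of the $k$-element subsets. Hence there are $t_S\ge0$ with
\[
\sum_S t_S=1\quad\text{and}\quad\sum_{S\ni j}t_S=s_j .
\]
Choose $\delta\in(0,1)$ with $(1-\delta)s_j>v_j$ for all $j$, and a compactly supported smooth function $\chi\colon M\to[0,1)$ with $\int\chi\,\Omega=(1-\delta)V$. Let $\theta_S$ be a non-negative $2n$-form of integral $1$ with compact support in the open set $\bigcap_{j\in S}U_j$, which contains $p_S$. The volume form
\[
\Omega':=(1-\chi)\,\Omega+(1-\delta)V\sum_S t_S\,\theta_S
\]
differs from $\Omega$ by a compactly supported form of integral zero, and
\[
\int_{U_j}\Omega'\ \ge\ (1-\delta)Vs_j\ >\ \vol A_j .
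\]
Take $h\in\Diff(M)$ with $h^*\Omega=\Omega'$. The connected open sets $h(U_j)$ form an $\cI$-free tuple, and $\vol h(U_j)>\vol A_j$. By Lemma~\ref{l:moser}, each $A_j$ can be moved into $h(U_j)$ by an element of $\Dvol(M)$. Theorem~\ref{t:main} now gives (i). \qed

\section{Coverings and barriers}\label{s:appl}

\subsection{Proof of Theorem~\ref{t:cover}}
Put $A_j:=M\setminus O_j$ and $k:=m-1\ge2$. Images of the $O_j$ cover $M$ exactly when the corresponding images of the $A_j$ have multiplicity at most $k$. The inequality $\sum\vol A_j<k\vol M$ is equivalent to $\sum\vol O_j>\vol M$. So the statement is a special case of Theorem~\ref{t:pack}. \qed

\subsection{Proof of Theorem~\ref{t:atlas}}
Since $[\omega]^n\ne0$, the cup-length estimate gives $B(M)\ge n+1\ge3$. The two conditions are therefore necessary, by the definition of $B(M)$ and by Theorem~\ref{t:cover}.

Conversely, if $m\ge B(M)$, then $M$ is covered by $m$ smoothly embedded open balls, and hence by $m$ smoothly embedded closed balls. An ambient isotopy shrinks the $j$-th closed ball and carries it into $U_j$. Thus condition (ii) of Theorem~\ref{t:cover} holds, and the $\phi_j$ exist.

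Finally, $m\ge\Gamma(M,\omega)$ is equivalent to $m\vol B^{2n}(c_G(M))>\vol M$. This holds exactly when there are $m$ Darboux balls in $M$ whose volumes add up to more than $\vol M$. The formula for $S_B$ follows. \qed

\subsection{Proof of Theorem~\ref{t:three}}
{\bf Step 1: A smooth covering.}
Take the barycentric subdivision of a smooth triangulation of $M$, and label each vertex by the dimension of the simplex of which it is the barycentre. Since $3n\ge2n+1$, we can split the labels $0,\dots,2n$ into three groups of at most $n$ elements. Let $P_1,P_2,P_3$ be the full subcomplexes spanned by the vertices of the three groups. They have dimension at most $n-1$.

Let $\lambda_i$ be the piecewise linear function that equals $1$ at the vertices of $P_i$ and $0$ at the other vertices. Then $P_i=\{\lambda_i=1\}$, and the compact sets $L_i:=\{\lambda_i\ge\frac13\}$ cover $M$. At a point where $0<\lambda_i<1$, some vector tangent to the open simplex through that point increases $\lambda_i$. A local extension of this vector increases $\lambda_i$ on all adjacent top-dimensional simplices. A partition of unity thus gives a smooth vector field on $\{0<\lambda_i<1\}$ along which $\lambda_i$ increases at a locally uniform rate. After a cut-off, its flow pushes $L_i$ into any given neighbourhood of $P_i$.

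Hence, if an open set contains an image of $P:=P_1\cup P_2\cup P_3$ under $\Diff(M)$, then three of its images under $\Diff(M)$ cover $M$.

\smallskip\noindent
{\bf Step 2: A large set of small displacement energy.}
By Vitali's covering theorem, more than nine tenths of the volume of $M$ can be filled by finitely many disjoint symplectically embedded polydiscs $B^2(a_\alpha)^n$ with $a_\alpha<\eps/2$. In each polydisc choose a smooth closed ball $b_\alpha\subset\{\operatorname{Re}z_1>0\}$ that has more than two fifths of its volume. The time-one map of $\frac\pi2|z_1|^2$ is the half-turn in the first factor. It exchanges $b_\alpha$ with a disjoint ball $b'_\alpha$. Cutting off these Hamiltonians near the boundaries of the polydiscs, we obtain $\psi_0\in\Ham(M)$ of Hofer norm less than $\eps/2$ that exchanges the disjoint sets
\[
b:=\bigcup b_\alpha\quad\text{and}\quad b':=\bigcup b'_\alpha .
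\]
Note that $\vol b>\frac13\vol M$.

The set $b'$ is a finite disjoint union of smooth closed balls. So its complement is connected and contains an image of $P$ under $\Diff(M)$. Add to this image finitely many arcs in $M\setminus b'$, so as to obtain a set $P'$ for which $E:=b\cup P'$ is connected. Since $E\cap b'=\emptyset$,
\[
\psi_0(b)\cap E=\emptyset\quad\text{and}\quad\psi_0(E)\cap b=\emptyset .
\]
These conditions persist under small perturbations of $\psi_0$. As $n\ge2$, the set $P'$ is a finite union of submanifolds of dimension at most $n-1$. Finitely many Hamiltonian vector fields span $TM$, so by parametric transversality there is $\psi\in\Ham(M)$, arbitrarily close to $\psi_0$ in the $C^\infty$-topology and in Hofer's metric, with $\psi(P')\cap P'=\emptyset$. Then $\psi$ displaces $E$, and hence the closure of a connected open neighbourhood $O$ of $E$.

The displacement energy of $O$ is less than $\eps$, and $3\vol O>\vol M$. By Step~1 and Theorem~\ref{t:cover}, three Hamiltonian images of $O$ cover $M$. \qed

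\subsection{Proof of Theorem~\ref{t:barrier}}
By Lemma~\ref{l:moser} we may assume that $f\in\Dvol(M)$. The proper closed sets $f(K)$, $M\setminus O$ and $M\setminus b$ have no common point, since already the first two are disjoint. Theorem~\ref{t:main} with $\cI=\{\{1,2,3\}\}$ gives $\phi_1,\phi_2,\phi_3\in\Ham(M)$ such that
\[
\phi_1(K)\subset\phi_2(O)\cup\phi_3(b) .
\]
The maps $\phi:=\phi_2^{-1}\phi_1$ and $\psi:=\phi_1^{-1}\phi_3$ are as required. \qed

\begin{thebibliography}{99}

\bibitem{Ba78}
A.~Banyaga, Sur la structure du groupe des diff\'eomorphismes qui pr\'eservent une forme symplectique, \emph{Comment. Math. Helv.} 53 (1978), 174--227.

\bibitem{Bi01}
P.~Biran, Lagrangian barriers and symplectic embeddings, \emph{Geom. Funct. Anal.} 11 (2001), 407--464.

\bibitem{Bo69}
W.~M.~Boothby, Transitivity of the automorphisms of certain geometric structures, \emph{Trans. Amer. Math. Soc.} 137 (1969), 93--100.

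\bibitem{EP06}
M.~Entov and L.~Polterovich, Quasi-states and symplectic intersections, \emph{Comment. Math. Helv.} 81 (2006), 75--99.

\bibitem{EPZ07}
M.~Entov, L.~Polterovich and F.~Zapolsky, Quasi-morphisms and the Poisson bracket, \emph{Pure Appl. Math. Q.} 3 (2007), 1037--1055.

\bibitem{Gr85}
M.~Gromov, Pseudo holomorphic curves in symplectic manifolds, \emph{Invent. Math.} 82 (1985), 307--347.

\bibitem{Gu08}
L.~Guth, Symplectic embeddings of polydisks, \emph{Invent. Math.} 172 (2008), 477--489.

\bibitem{HHO}
P.~Haim-Kislev, R.~Hind and Y.~Ostrover, On the existence of symplectic barriers, arXiv:2301.01822.

\bibitem{Ka73}
A.~B.~Katok, Ergodic perturbations of degenerate integrable Hamiltonian systems, \emph{Izv. Akad. Nauk SSSR Ser. Mat.} 37 (1973), 539--576.

\bibitem{LM95}
F.~Lalonde and D.~McDuff, The geometry of symplectic energy, \emph{Ann. of Math.} 141 (1995), 349--371.

\bibitem{LS94}
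F.~Laudenbach and J.-C.~Sikorav, Hamiltonian disjunction and limits of Lagrangian submanifolds, \emph{Internat. Math. Res. Notices} (1994), no.~4, 161--168.

\bibitem{MP94}
D.~McDuff and L.~Polterovich, Symplectic packings and algebraic geometry, \emph{Invent. Math.} 115 (1994), 405--434.

\bibitem{Mo65}
J.~Moser, On the volume elements on a manifold, \emph{Trans. Amer. Math. Soc.} 120 (1965), 286--294.

\bibitem{OAI}
OpenAI, Symplectic ball packings in higher dimensions, preprint (2026), github.com/openai/math.

\bibitem{OS}
E.~Opshtein and F.~Schlenk, Liouville polarisations and the rigidity of their Lagrangian skeleta in dimension~4, arXiv:2407.09408.

\bibitem{RS07}
Yu.~B.~Rudyak and F.~Schlenk, Minimal atlases of closed symplectic manifolds, \emph{Commun. Contemp. Math.} 9 (2007), 811--855.

\bibitem{SSVZ}
K.~Sackel, A.~Song, U.~Varolgunes and J.~J.~Zhu, On certain quantifications of Gromov's non-squeezing theorem, with an appendix by J.~Brendel, \emph{Geom. Topol.} 28 (2024), arXiv:2105.00586.

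\bibitem{Sch05}
F.~Schlenk, \emph{Embedding problems in symplectic geometry}, De Gruyter Expositions in Mathematics 40, Walter de Gruyter, Berlin, 2005.

\bibitem{SY}
K.~Siegel and Y.~Yao, On symplectic packing problems in higher dimensions, preprint (2023).

\bibitem{Su76}
D.~Sullivan, Cycles for the dynamical study of foliated manifolds and complex manifolds, \emph{Invent. Math.} 36 (1976), 225--255.

\end{thebibliography}

\end{document}
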